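\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Eis}{\operatorname{Eis}}

\begin{document}

\title[The GKZ theorem and Beilinson's regulator]{The Gross-Kohnen-Zagier theorem and Beilinson's regulator over number fields of arbitrary degree}
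\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over the number field generated by its $j$-invariant. We use relations between Heegner cycles to prove that Beilinson's regulator on $K_1$ is surjective, at all archimedean places at once, for $\Sym^{2m}E\otimes\chi$, where $m\geq1$ and $\chi$ is a trivial or quadratic Dirichlet character of sign $(-1)^m$. No automorphy of $E$ is used.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Gross, Kohnen and Zagier \cite{GKZ} says that Heegner points of varying discriminant satisfy all the linear relations satisfied by the Fourier coefficients of Jacobi forms. In higher weight, Heegner points give way to Heegner cycles on Kuga-Sato varieties. Building on Zhang's height formula \cite{Zh}, Xue \cite{Xue} proved the corresponding statement assuming that the height pairing is definite. Longo and Nicole \cite{LN} put Xue's theorem in Hida families, under the same assumption, and proposed this as a first case of a $p$-adic Kudla program. Recently Du \cite{Du} proved that the relations hold unconditionally, and modulo rational equivalence.

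In this paper we study the rational equivalences themselves. In weight two a relation between Heegner points is the divisor of a modular function, which can be evaluated at an arbitrary elliptic curve $E$. In weight $2m+2$ the modular function is replaced by a higher Chow cycle, and its value at $E$ is a motivic cohomology class for $\Sym^{2m}E$. Such classes are predicted by the following consequence of Beilinson's conjectures \cite{Be}, known as the Hodge-$\mathcal D$-conjecture for $K_1$ (see \cite{Ja}).

\begin{conjecture}\label{conj}
Let $X$ be a smooth projective variety over a number field $F$. For all $i$ the regulator
$\CH^i(X,1)\otimes\R\rightarrow H^{2i-1}_{\mathcal D}(X_{/\R},\R(i))$
is surjective.
\end{conjecture}

The target is a direct sum over the archimedean places of $F$. The conjecture therefore asks for more than a non-zero regulator at each place: the classes must be defined over $F$, and they must tell the places apart. This second requirement is our main concern.

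Let $E$ be an elliptic curve without complex multiplication over a number field $F$ with $r_1$ real and $r_2$ complex places. Let $m\geq1$, and let $\chi$ be a trivial or quadratic Dirichlet character with $\chi(-1)=(-1)^m$. Write $H_{\mathcal M}(E,m,\chi)$ for the first motivic cohomology group of $\Sym^{2m}h^1(E)(m+1)\otimes\chi$ over $F$; a concrete definition is in Section \ref{sec:reg}. The Deligne cohomology of this motive is $\R^{r_1+r_2}$, and $r_1+r_2$ is the expected order of vanishing of $L(\Sym^{2m}E\otimes\chi,s)$ at $s=m$. We make one assumption.

\begin{assumption}\label{ass}
$F=\Q(j(E'))$ for some elliptic curve $E'$ isogenous to $E$ over $\bar\Q$.
\end{assumption}

It puts no restriction on the field $F$. Our main result, proved in \S\ref{sec:main}, is the following.

\begin{theorem}\label{ResultI}
Under Assumption $\ref{ass}$, Beilinson's regulator
\[\reg:H_{\mathcal M}(E,m,\chi)\otimes\R\longrightarrow\R^{r_1+r_2}\]
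is surjective.
\end{theorem}

The regulators of our classes are values of the higher Green function $G$ of \cite{GZ}, \cite{GKZ}, with one variable at a Heegner divisor and the other at a conjugate of $E$. To separate the conjugates we prove the following analytic statement. Here $\T$ is the real Hecke algebra of level one, $\Eis(z,s)$ is the real analytic Eisenstein series, and functions of a point are extended linearly to divisors.

\begin{theorem}\label{ResultII}
Let $K$ be an imaginary quadratic field of discriminant less than $-4$. Let $A$ be a real divisor on the $j$-line, supported on points with complex multiplication by orders of $K$, such that $\Eis(A,s)$ is not identically zero. Let $z_1,\dots,z_d$ be non-CM points of the upper half plane whose $j$-invariants are algebraic, no two of them being equal or complex conjugate. Then the vectors
\[\big(G(z_1,TA),\dots,G(z_d,TA)\big),\qquad T\in\T,\]
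span $\R^d$.
\end{theorem}

The idea is to extract the continuous spectrum from a linear relation between these values. The obstacle is the logarithmic singularity of $G$, because of which its spectral expansion is not known to converge absolutely. We show that it does converge absolutely along the curve traced out by the Eisenstein series in the joint spectrum of sufficiently many Hecke operators. A transcendence measure of Masser controls the remaining error.

Two consequences of Theorem \ref{ResultI} are proved in \S\ref{sec:cons}.

\begin{corollary}\label{cor1}
Let $F$ be totally real, or contain an imaginary quadratic field, and let $E/F$ be a non-CM elliptic curve with $F=\Q(j(E))$. Then Conjecture $\ref{conj}$ holds for all powers of $E$, in every codimension.
\end{corollary}

\begin{corollary}\label{cor2}
Let $E/\Q$ be a non-CM elliptic curve. Then the conclusion of Theorem $\ref{ResultI}$ holds over the field of definition of any finite cyclic subgroup of $E(\bar\Q)$. In particular, suppose that $p$ is odd and that the Galois action on $E[p]$ has image $\GL_2(\mathbb F_p)$, and let $\mathrm{St}_p$ be the Steinberg representation of this group. Then the regulator of $\Sym^{2m}h^1(E)(m+1)\otimes\mathrm{St}_p\otimes\chi$ is surjective, with target of dimension $(p+1)/2$.
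\end{corollary}

Earlier cases of Conjecture \ref{conj} include products of two modular curves \cite{Be}, which give results for $m=1$ and $F=\Q$ by means of a modular parametrization. Over $\C$, Chen and Lewis \cite{CL} treated general K3 and abelian surfaces. The link between relations among Heegner cycles and higher Chow cycles is due to Sreekantan \cite{Sr}. That regulators of such cycles are higher Green functions is the idea of Mellit \cite{Me}; see also Brown and Fonseca \cite{BF}. Section \ref{sec:cycles} combines these ideas with Du's theorem and a computation close to one in \cite{Zh}. The new argument is in Section \ref{sec:green}. Its use of Hecke operators to bound a spectral measure is in the spirit of the amplification method \cite{IS}, and transcendence estimates were used in \cite{Ha} to keep CM points away from a fixed algebraic point.

\begin{remark}
These results fall short of Beilinson's full conjecture: we do not show that our classes are integral, and we do not relate their regulators to $L$-values. Nor do we prove the definiteness of the height pairing assumed in \cite{Xue} and \cite{LN}. The only preprint on which the proofs depend is \cite{Du}, from which we need the existence of a single non-trivial relation.
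\end{remark}

\section{Regulators}\label{sec:reg}

This section fixes notation for the motivic cohomology of even symmetric powers. Throughout, $\bar\Q\subset\C$, the integer $m\geq1$ is fixed, and $\lambda=m(m+1)$. We view $\chi$ as a character of $G_\Q$. A subscript $\Q$ or $\R$ denotes extension of scalars.

For a smooth variety $X$, an element of Bloch's group $\CH^{m+1}(X,1)$ is represented by a finite sum $\sum_a(V_a,f_a)$, where $V_a\subset X$ is irreducible of codimension $m$, $f_a$ is a non-zero rational function on $V_a$, and $\sum_a\operatorname{div}(f_a)=0$. We use the functoriality and the localization sequence of these groups \cite{Bl}.

Let $E$ be an elliptic curve. The group $\{\pm1\}^{2m}\rtimes S_{2m}$ acts on $E^{2m}$. Let $\varepsilon$ be the projector attached to the character which is the product map on $\{\pm1\}^{2m}$ and the sign on $S_{2m}$. It cuts out the motive $\Sym^{2m}h^1(E)$, see \cite{Sc}.

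Let $\tau=x+iy$ be in the upper half plane $\HH$, and let $E_\tau=\C/(\Z+\Z\tau)$. Write the coordinate on $E_\tau$ as $a+\tau b$ with $a,b$ real, and put $\theta=da+\tau\,db$. This is a form of type $(1,0)$ on the total space of the family over $\HH$. For $p+q=2m$, let $e_{p,q}$ be the average of the forms $\vartheta_1\wedge\dots\wedge\vartheta_{2m}$ on the $2m$-fold fibre power, where $\vartheta_i$ is the pull-back from the $i$-th factor of $\theta$ for $p$ values of $i$, and of $\bar\theta$ for the others. Put
\[\eta=y^{-m}e_{m,m}.\]
This real form is invariant under $\mathrm{SL}_2(\Z)$. On each fibre it spans the $(m,m)$-part of $\varepsilon H^{2m}(E_\tau^{2m},\C)$, and $\int\eta\wedge\eta$ is a non-zero constant. An isogeny of degree $n$ pulls $\eta$ back to $n^m\eta$.

For $E$ over $\C$ and $\xi=\sum_a(V_a,f_a)$ in $\varepsilon\CH^{m+1}(E^{2m},1)_\R$, Beilinson's regulator of $\xi$ is, up to a non-zero constant, the real number
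\[r(\xi)=\sum_a\int_{V_a}\log|f_a|\,\eta\]
(see \cite{Ja}). If $\varphi$ is an isogeny of degree $n$ with target $E$, and $c$ is complex conjugation, then
\begin{equation}\label{functorial}
r(\varphi^*\xi)=n^m\,r(\xi),\qquad r(c\xi)=(-1)^m\,r(\xi).
\end{equation}
The first formula holds because $\varphi$ has degree $n^{2m}$ on the $2m$-th power. The second holds because $c$ preserves $\eta$ and multiplies the orientation of $V_a$ by $(-1)^m$.

Now let $E$ be defined over a number field $F\subset\bar\Q$, and set
\[H_{\mathcal M}(E,m,\chi)=\big\{\xi\in\varepsilon\CH^{m+1}(E^{2m}_{\bar\Q},1)_\Q\ :\ \sigma\xi=\chi(\sigma)\xi\ \text{ for all }\sigma\in G_F\big\}.\]
For $\xi$ in this group and $\sigma\in G_\Q$, the class $\sigma\xi$ lives on $(\sigma E)^{2m}$. By \eqref{functorial} and the condition $\chi(-1)=(-1)^m$, the number
\[r_v(\xi)=\chi(\sigma)\,r(\sigma\xi)\]
depends only on the archimedean place $v$ of $F$ defined by $\sigma$. The map in Theorem \ref{ResultI} is $\reg=(r_v)_{v\mid\infty}$.

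Let $\Delta=4y^2\partial_\tau\partial_{\bar\tau}$ be the hyperbolic Laplacian.

\begin{lemma}\label{ddbar}
For every smooth function $\phi$ on $\HH$ we have, on the total space,
\[\partial\bar\partial(\phi\,\eta)=\frac{(\Delta-\lambda)\phi}{4y^2}\;d\tau\wedge d\bar\tau\wedge\eta.\]
\end{lemma}

\begin{proof}
From $d\theta=d\tau\wedge db$ and $db=(\theta-\bar\theta)/2iy$ we get
\[de_{p,q}=\frac{p\,d\tau}{2iy}\wedge(e_{p,q}-e_{p-1,q+1})+\frac{q\,d\bar\tau}{2iy}\wedge(e_{p+1,q-1}-e_{p,q}).\]
In $d\eta$ the terms containing $e_{m,m}$ cancel against the derivative of $y^{-m}$. Hence $\partial\eta$ is divisible by $d\bar\tau$, and
\[\bar\partial(\phi\eta)=\phi_{\bar\tau}\,d\bar\tau\wedge\eta-\frac{m\,\phi\,y^{-m}}{2iy}\,d\tau\wedge e_{m-1,m+1}.\]
Applying $\partial$, the first term gives $\phi_{\tau\bar\tau}\,d\tau\wedge d\bar\tau\wedge\eta$, and the second gives $m(m+1)(2iy)^{-2}\phi\,d\tau\wedge d\bar\tau\wedge\eta$.
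\end{proof}

Put $\Gamma=\mathrm{PSL}_2(\Z)$. Let $H_s(z,w)$ be the kernel of $e^{s\Delta}$ on $\Gamma\backslash\HH$. We normalize the higher Green function as the kernel of $(\lambda-\Delta)^{-1}$:
\begin{equation}\label{green}
G(z,w)=\int_0^\infty e^{-\lambda s}H_s(z,w)\,ds .
\end{equation}
It is a non-zero constant multiple of the function $G_{m+1}$ of \cite{GZ}, and it tends to $0$ as $z$ tends to the cusp. For a prime $p$, the operator $T_p$ sums over the $p+1$ quotients of an elliptic curve by its subgroups of order $p$, and $\T=\R[T_p:p\text{ prime}]$. It acts on $L^2(\Gamma\backslash\HH)$ by self-adjoint operators commuting with $\Delta$, and $\|T_p\|\leq p+1$. On $\Eis(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\operatorname{Im}(\gamma z)^s$ the eigenvalue of $T_p$ is $p^s+p^{1-s}$.

\section{Heegner cycles and higher Chow cycles}\label{sec:cycles}

\subsection{Heegner cycles}

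Let $D_0$ be the fundamental discriminant attached to $\chi$, with $D_0=1$ if $\chi$ is trivial. Choose a fundamental discriminant $D_1$ prime to $D_0$ such that $D=D_0D_1<-4$. Put $K=\Q(\sqrt D)$, and fix a prime $\ell$ inert in $K$. For $i\geq0$ define the divisor
\[A_i=\sum_w\chi_{D_0}(w)[w]\]
on $\Gamma\backslash\HH$, where $w$ runs over the points with complex multiplication by the order of discriminant $D\ell^{2i}$, and $\chi_{D_0}$ is the genus character. We have $A_1=T_\ell A_0$, $A_2=T_\ell A_1-(\ell+1)A_0$, and $A_{i+1}=T_\ell A_i-\ell A_{i-1}$ for $i\geq2$. Thus $A_i$ is obtained from $A_0$ by a monic polynomial of degree $i$ in $T_\ell$. By Kronecker's factorization of genus $L$-series,
\begin{equation}\label{kronecker}
\Eis(A_0,s)=\Big(\frac{\sqrt{|D|}}{2}\Big)^{s}\,\frac{L\big(s,(\frac{D_0}{\cdot})\big)L\big(s,(\frac{D_1}{\cdot})\big)}{\zeta(2s)}.
\end{equation}

Let $w$ have discriminant $D'=D\ell^{2i}$. Let $\alpha$ be the endomorphism of $E_w$ which acts on the tangent space by the square root of $D'$ lying in $\HH$. Let $C_\alpha\subset E_w^2$ be its graph. The Heegner cycle at $w$ is
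\[S_w=c_m\,|D'|^{-m/2}\,\varepsilon\big((C_\alpha-C_{-\alpha})^{\times m}\big)\in\CH^m(E_w^{2m})_\R,\]
where the real constant $c_m\neq0$, which depends only on $m$, is chosen so that $S_w$ has cohomology class $\eta$ (cf.\ \cite{Zh}).

Let $Y/\Q$ be the affine modular curve classifying elliptic curves with a basis of their $3$-torsion, and let $W\rightarrow Y$ be the $2m$-fold fibre power of the universal curve. If $A=\sum a_w[w]$ is a real combination of the $A_i$, let $S(A)$ be the vertical cycle on $W_{\bar\Q}$ equal to $a_wS_w$ in every fibre above $w$. It is fixed by $\varepsilon$ and by $\GL_2(\mathbb F_3)$. Moreover, fibre by fibre,
\begin{equation}\label{galois}
\sigma S(A)=\chi(\sigma)S(A)\qquad\text{for all }\sigma\in G_\Q.
\end{equation}
Indeed, for $\sigma\in G_K$ we have $\sigma S_w=S_{\sigma w}$, and $\chi_{D_0}(\sigma w)=\chi(\sigma)\chi_{D_0}(w)$ by genus theory. Complex conjugation preserves $\chi_{D_0}$ and changes the sign of $\alpha$, so it multiplies $S(A)$ by $(-1)^m=\chi(-1)$.

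\subsection{The GKZ theorem in Chow groups}

For a discriminant $D'<0$ such that $D'/D_0$ is a discriminant, the twisted Heegner cycle of level one and discriminant $D'$ is, up to a non-zero scalar, the following sum. One adds the normalized Heegner cycles attached to all classes of binary quadratic forms of discriminant $D'$, primitive or not, weighted by the genus character $\chi_{D_0}$ and by the inverse of the order of the stabilizer. Positive and negative definite forms contribute equally, because $D_0$ has sign $(-1)^m$. We quote the case $N=1$, $\kappa=m+1$ of the theorem on Chow-valued modularity in the introduction of \cite{Du}.

\begin{theorem}[Du]\label{Du}
The twisted Heegner cycles are the Fourier coefficients of a vector-valued cusp form of weight $m+\frac32$ with values in the Chow group of codimension $m+1$, with complex coefficients, of the compact Kuga-Sato variety over $\bar\Q$. In particular they span a finite-dimensional space.
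\end{theorem}

The restriction to $W$ of the twisted Heegner cycle of discriminant $D\ell^{2i}$ is a combination of $S(A_0),\dots,S(A_i)$ in which $S(A_i)$ has a non-zero coefficient. So the classes $S(A_i)$, $i\geq0$, are linearly dependent. In other words, there is a non-zero polynomial $t_0\in\R[X]$ such that
\begin{equation}\label{relation}
S\big(t_0(T_\ell)A_0\big)=0\quad\text{in }\CH^{m+1}(W_{\bar\Q})_\R.
\end{equation}

\subsection{Specialization at non-CM points}

By a \emph{system} we mean a rule $\xi$ which assigns to every non-CM elliptic curve $E/\bar\Q$ a class $\xi(E)\in\varepsilon\CH^{m+1}(E^{2m},1)_\R$, compatibly with isomorphisms, such that
\[\sigma\big(\xi(E)\big)=\chi(\sigma)\,\xi(\sigma E)\qquad\text{for all }\sigma\in G_\Q.\]
The algebra $\T$ acts on systems by
\[(T_p\xi)(E)=p^{-m}\sum_{C}\varphi_C^*\,\xi(E/C),\]
where $C$ runs over the subgroups of order $p$ and $\varphi_C:E\rightarrow E/C$ is the quotient map. By \eqref{functorial}, the map sending $\xi$ to the function $z\mapsto r(\xi(E_z))$ commutes with $\T$.

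\begin{proposition}\label{system}
There are a system $\xi$ and a non-zero polynomial $t\in\R[X]$ such that, with $A=t(T_\ell)A_0$, we have
\[r\big((T\xi)(E_z)\big)=G(z,TA)\]
for all $T\in\T$ and all non-CM points $z$ with $j(z)\in\bar\Q$.
\end{proposition}

\begin{proof}
Put $A'=t_0(T_\ell)A_0$. Let $U\subset Y$ be the complement of the points above the support of $A'$; it is defined over $\Q$. Consider the localization sequence over $\bar\Q$
\[\CH^{m+1}(W_U,1)_\R\longrightarrow\bigoplus_{u\notin U}\CH^m(W_u)_\R\longrightarrow\CH^{m+1}(W)_\R.\]
By \eqref{relation}, $S(A')$ is the boundary of a class $\Xi$. This class is fixed by an open subgroup of $G_\Q$. Averaging and using \eqref{galois}, we may assume that $\Xi$ is fixed by $\varepsilon$ and by $\GL_2(\mathbb F_3)$, and that $G_\Q$ acts on it through $\chi$. The restrictions of $\Xi$ to the non-CM fibres then form a system $\xi'$. Let $f(z)$ be the regulator of the restriction of $\Xi$ to the fibre at $z$. It is a $\Gamma$-invariant function on $\HH$, defined away from the support of $A'$.

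We first note that $f$ is continuous and of moderate growth. The class $\Xi$ defines an extension of $\R$ by $\Sym^{2m}H^1(m+1)$ in the category of variations of mixed Hodge structure on $U(\C)$, whose fibres are the extensions attached to the restrictions of $\Xi$ (see \cite{KL}). It is admissible, being of geometric origin \cite{SZ}. The function $f$ is obtained by pairing with $\eta$ the difference between a holomorphic lift of $1$ to $F^0$ and a flat real lift of $1$, and then taking a real or imaginary part. Near a cusp, admissibility allows us to choose the first lift in Deligne's canonical extension. In a flat frame over a vertical strip, both lifts and $\eta$ then have coordinates bounded by a power of $y$.

Next, represent $\Xi$ by a real combination of pairs $(V_a,f_a)$, take the closures of the $V_a$ in $W$, and let $R$ be the corresponding combination of the currents $\log|f_a|\,\delta_{V_a}$ on $W(\C)$. Define a distribution on $Y(\C)$ by
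\[\tilde f(\phi)=\big\langle R,\ \phi\;y^{-2}dx\wedge dy\wedge\eta\big\rangle.\]
By Fubini's theorem it agrees with $f$ on $U(\C)$. By the Poincar\'e-Lelong formula, $\frac i\pi\partial\bar\partial R$ is integration over a vertical cycle whose class in each fibre is that of $S(A')$. Evaluate this identity on $\phi\eta$ and apply Lemma \ref{ddbar}. Since $\int_{S_w}\eta=\int\eta\wedge\eta$ is a non-zero constant, we obtain
\[(\lambda-\Delta)\tilde f=c_1\,\delta_{A'}\]
with $c_1\neq0$. Hence $f-c_1G(\cdot,A')$ extends to a smooth $\Gamma$-invariant solution of $\Delta h=\lambda h$ of moderate growth. Its constant term is a combination of $y^{m+1}$ and $y^{-m}$. After subtracting a multiple of $\Eis(z,m+1)$ it becomes square integrable, and then it vanishes because $\lambda>0$. Therefore
\[f(z)=c_1\,G(z,A')+c_2\Eis(z,m+1).\]
The operator $T'=T_\ell-\ell^{m+1}-\ell^{-m}$ kills the last term. Take $\xi=c_1^{-1}T'\xi'$ and $A=T'A'$. This gives the formula for $T=1$, and the general case follows from $T\,G(\cdot,A)=G(\cdot,TA)$.
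\end{proof}

\section{Higher Green functions at non-CM points}\label{sec:green}

Here we prove Theorem \ref{ResultII}. Let $K$, $A$ and $z_1,\dots,z_d$ be as in its statement, and let $B=\sum_i\beta_i[z_i]$ with $\beta_i\in\R$. We must show that if
\begin{equation}\label{hyp}
G(B,TA)=0\qquad\text{for all }T\in\T,
\end{equation}
then $B=0$. This is the combination of Propositions \ref{extraction} and \ref{independence} below.

\subsection{Spectral measures at CM points}

Put $g=81$, and fix distinct primes $p_1,\dots,p_g$ which are inert in $K$ and do not divide the conductor of any point of $A$. The joint spectrum of $\mathbf T=(T_{p_1},\dots,T_{p_g})$ on $L^2(\Gamma\backslash\HH)$ lies in the box
\[\Omega=\prod_{i=1}^g[-p_i-1,\,p_i+1],\]
on which we use the sup distance. Let $\Pi$ be the joint projection-valued measure. Implied constants, and constants called $C$, may depend on $A$, $B$, $m$ and the $p_i$.

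For $s>0$ put $a_s=H_{s/2}(\cdot,A)$ and $b_s=H_{s/2}(\cdot,B)$. Define a positive measure and a signed measure on $\Omega$ by
\[\nu_s=\langle\Pi(\cdot)a_s,a_s\rangle,\qquad\mu_s=\langle\Pi(\cdot)a_s,b_s\rangle.\]
For a real polynomial $P$ we have
\begin{equation}\label{moments}
\int P\,d\mu_s=H_s\big(B,P(\mathbf T)A\big),\qquad\int P^2d\nu_s=H_s\big(P(\mathbf T)A,P(\mathbf T)A\big).
\end{equation}
For a bounded Borel function $\psi$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{CS}
\int|\psi|\,d|\mu_s|\leq\|b_s\|\Big(\int|\psi|^2d\nu_s\Big)^{1/2}.
\end{equation}

The kernel $H_s$ is the sum over $\Gamma$ of the heat kernel of $\HH$, which is at most $(4\pi s)^{-1}e^{-\operatorname{dist}^2/4s}$. If $s\leq1$ and $\Sigma\subset\HH$ is $\sqrt s$-separated, comparing areas of discs shows that
\begin{equation}\label{packing}
\sum_{w\in\Sigma}e^{-\operatorname{dist}(z,w)^2/8s}\ll1,
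\end{equation}
uniformly in $z$, $s$ and $\Sigma$. For small $s$ this applies to any fixed $\Gamma$-orbit. As $\|a_s\|$ and $\|b_s\|$ decrease with $s$, it follows that
\begin{equation}\label{mass}
\|a_s\|^2+\|b_s\|^2\ll1+s^{-1}.
\end{equation}

\begin{lemma}\label{tree}
Let $P$ have degree at most $n$ in each variable, with $n\geq1$, and write $P(\mathbf T)A=\sum c_w[w]$. The support of this divisor has at most $e^{Cn}$ points, their discriminants are at most $e^{Cn}$ in absolute value, and its inverse image in $\HH$ is $e^{-Cn}$-separated. Moreover
\[\sum c_w^2\ll\int_\Omega P(x)^2dx.\]
\end{lemma}

\begin{proof}
The first two assertions are clear. Distinct CM points of $\HH$, of discriminants $D'$ and $D''$, have $\cosh\operatorname{dist}=N/\sqrt{D'D''}>1$ for an integer $N$. Hence $\sinh^2\operatorname{dist}\geq1/(D'D'')$, which is the third assertion.

Points with complex multiplication by $K$ are lattices in $K$ modulo $K^\times$. The operators $T_{p_i}$ change only the components of a lattice at the $p_i$. An element of $K^\times$ which preserves all the other components is a unit away from the $p_i$, so it lies in $\pm\prod p_i^\Z$. Thus the points reached from a point of $A$ are the vertices of a product of $(p_i+1)$-regular trees, on which the $T_{p_i}$ act as the adjacency operators. Since the $p_i$ are inert, exactly one vertex has conductor prime to all of them. So different points of $A$ give disjoint products of trees.

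It follows that $\sum c_w^2$ is a constant times the integral of $P^2$ against the product of the spectral measures of the trees at a vertex. For the $(p+1)$-regular tree this measure has the bounded density
\[\frac{(p+1)\sqrt{4p-x^2}}{2\pi\big((p+1)^2-x^2\big)},\qquad|x|\leq2\sqrt p.\qedhere\]
\end{proof}

For small $s$ we write $L=\log(1/s)$.

\begin{lemma}\label{balls}
There is $s_1>0$ such that, for $s\leq s_1$ and $L^{-1/4}\leq\rho\leq1$, every ball of radius $\rho$ centred in $\Omega$ has $\nu_s$-measure $\ll s^{-1}\rho^{g}$.
\end{lemma}

\begin{proof}
Let $x^0$ be the centre, put $n=\lceil\rho^{-2}\rceil$, and let
\[P(x)=\prod_{i=1}^g\Big(1-\frac{(x_i-x_i^0)^2}{(2p_i+2)^2}\Big)^n.\]
Then $P\gg1$ on the ball, and $\int_\Omega P^2dx\ll n^{-g/2}\leq\rho^g$. Since $n\leq2L^{1/2}$, Lemma \ref{tree} shows that for small $s$ the inverse image in $\HH$ of the support of $P(\mathbf T)A=\sum c_w[w]$ is $\sqrt s$-separated. By \eqref{moments}, \eqref{packing} and the inequality $2|c_wc_{w'}|\leq c_w^2+c_{w'}^2$, we get
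\[\int P^2d\nu_s=\sum_{w,w'}c_wc_{w'}H_s(w,w')\ll s^{-1}\sum_wc_w^2\ll s^{-1}\rho^g.\qedhere\]
\end{proof}

\subsection{The continuous spectrum}

We use the following transcendence measure, a special case of \cite[Ch.~I, Thm.~I]{Ma}.

\begin{theorem}[Masser]\label{Masser}
Let $z\in\HH$ be a non-CM point with $j(z)$ algebraic. There is $c>0$ such that $|z-\alpha|\geq c\exp(-(\log H)^{7/2})$ for all $H\geq3$ and all quadratic numbers $\alpha$ of naive height at most $H$.
\end{theorem}

\begin{proposition}\label{extraction}
If \eqref{hyp} holds, then $\Eis(B,\cdot)$ vanishes identically.
\end{proposition}

\begin{proof}
The Eisenstein series with parameter $\frac12+it$ has joint eigenvalue
\[\iota(t)=\big(2\sqrt{p_i}\cos(t\log p_i)\big)_i\in\Omega.\]
The map $\iota$ is Lipschitz. It is injective on $t\geq0$. Indeed, if $\iota(t)=\iota(t')$, then for one choice of sign $(t\pm t')\log p_i\in2\pi\Z$ for two different indices $i$, and this forces $t\pm t'=0$.

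Fix a compact interval $I\subset[0,\infty)$, and put $\mathcal C=\iota(I)$. Constants may now depend on $I$. Write $\mathcal C^\rho$ for the closed $\rho$-neighbourhood of $\mathcal C$ in $\Omega$. It is covered by $O(1/\rho)$ balls of radius $\rho$. Since $g-1=80$, Lemma \ref{balls} gives
\begin{equation}\label{tube}
\nu_s(\mathcal C^\rho)\ll s^{-1}L^{-4}\qquad\text{for }\rho=L^{-1/20},\ s\leq s_1.
\end{equation}
By \eqref{CS} and \eqref{mass}, $|\mu_s|(\mathcal C)\ll s^{-1}L^{-2}$, which is integrable at $s=0$. Hence
\[\mu=\int_0^\infty e^{-\lambda s}\,\mu_s|_{\mathcal C}\;ds\]
is a finite signed measure on $\mathcal C$. We claim that $\mu(\mathcal C)=0$.

Let $Q_n$ be the Bernstein polynomial on $\Omega$, of degree $n$ in each variable, of the function $\max\big(0,\,1-n^{1/4}\operatorname{dist}(x,\mathcal C)\big)$. This function has Lipschitz constant $n^{1/4}$, so $Q_n$ approximates it within $O(n^{-1/4})$. Put $P_n=Q_n^{40}$. Then $0\leq P_n\leq1$ on $\Omega$, the $P_n$ converge pointwise to the characteristic function of $\mathcal C$, and $P_n\ll n^{-10}$ outside $\mathcal C^{n^{-1/4}}$. By \eqref{hyp}, \eqref{green} and \eqref{moments},
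\begin{equation}\label{zero}
\int_0^\infty e^{-\lambda s}\Big(\int P_n\,d\mu_s\Big)ds=0.
\end{equation}
We split the outer integral at $s=\exp(-n^5)$.

Consider first the range $s\leq\exp(-n^5)$. Write $P_n(\mathbf T)A=\sum c_w[w]$. By Lemma \ref{tree}, $\sum|c_w|\leq e^{Cn}$. A lift of one of the $w$ within distance $1$ of some $z_i$ lies in a fixed compact set, so it is a quadratic number of height at most $e^{Cn}$. By Theorem \ref{Masser}, for large $n$ every $w$ is at distance at least $\delta=\exp(-n^4)$ from the orbits $\Gamma z_i$. Applying \eqref{packing} to these orbits, we find
\[H_s(z_i,w)\ll s^{-1}e^{-\delta^2/8s}\leq8\delta^{-2}.\]
So this range contributes $O\big(\exp(Cn+2n^4-n^5)\big)$ to \eqref{zero}, which tends to $0$.

Now let $\exp(-n^5)\leq s\leq s_1$. Then $L\leq n^5$, so $n^{-1/4}\leq L^{-1/20}$ and $n^{-20}\leq L^{-4}$. By \eqref{tube} and \eqref{mass},
\[\int P_n^2\,d\nu_s\leq\nu_s\big(\mathcal C^{n^{-1/4}}\big)+O(n^{-20})\,\nu_s(\Omega)\ll s^{-1}L^{-4}.\]
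By \eqref{CS}, the inner integral in \eqref{zero} is therefore $O(s^{-1}L^{-2})$, uniformly in $n$. For $s\geq s_1$ it is uniformly bounded. For each fixed $s$ it tends to $\mu_s(\mathcal C)$. The claim follows by dominated convergence.

The claim applies to every compact subinterval of $I$, so $\mu=0$. We now use the spectral decomposition of $L^2(\Gamma\backslash\HH)$, see \cite[Ch.~7]{Iw}. The discrete spectrum contributes to each $\mu_s$ a measure carried by a fixed countable subset of $\Omega$. Outside that subset, $\mu$ is the image under $\iota$ of
\[\frac1{2\pi}\,\frac{\Eis(B,\tfrac12+it)\,\overline{\Eis(A,\tfrac12+it)}}{\lambda+\frac14+t^2}\;dt.\]
So this density vanishes on $I$. Since $\Eis(A,\cdot)$ is a non-zero meromorphic function, $\Eis(B,\cdot)=0$.
\end{proof}

\subsection{Independence of Eisenstein series}

\begin{lemma}\label{lattices}
The characteristic functions of distinct lattices of covolume $1$ in $\Q^2$ are linearly independent.
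\end{lemma}

\begin{proof}
These functions extend continuously to the finite ad\`eles, where they are products of local characteristic functions, and $\Q^2$ is dense. So it suffices to treat a finite set of lattices in $\Q_p^2$ with the same volume as $\Z_p^2$. Each has the form $p^{-a}\Z_pe_1\oplus p^a\Z_pe_2$, for some $a\geq0$ and some basis $e_1,e_2$ of $\Z_p^2$. Choose one, $M$, with $a$ maximal. All the lattices in the set contain $p^a\Z_p^2$. Any of them which contains $p^{-a}e_1$ therefore contains $M$, and so equals $M$. Evaluating a linear relation at $p^{-a}e_1$ shows that the coefficient of $M$ is zero, and we conclude by induction.
\end{proof}

\begin{proposition}\label{independence}
If $\Eis(B,\cdot)$ vanishes identically, then $B=0$.
\end{proposition}

\begin{proof}
By symmetry it suffices to prove that $\beta_1=0$. Put $q_i(a,b)=|az_i+b|^2/\operatorname{Im}z_i$. These are positive definite real quadratic forms of determinant $1$. By the hypotheses on the $z_i$, none is proportional to a rational form, and no two are equivalent under $\GL_2(\Z)$. The function $2\zeta(2s)\Eis(z_i,s)$ is the Epstein zeta function of $q_i$. By uniqueness of the coefficients of a general Dirichlet series,
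\begin{equation}\label{count}
\sum_i\beta_i\,\#\{u'\in\Z^2:q_i(u')=q_1(u)\}=0\qquad\text{for all non-zero }u\in\Q^2.
\end{equation}

Expand $q_1(u)-q_i(u')$ in a basis of the $\Q$-vector space spanned by its coefficients. The rational quadratic forms so obtained define a subvariety $V_i\subset\mathbb P^3_\Q$, whose rational points are the rational solutions of $q_1(u)=q_i(u')$. It is contained in the irreducible complex quadric defined by this equation. It is not the whole quadric, because $q_1$ is not proportional to a rational form. Hence $\dim V_i\leq1$. Since the forms are definite, the lines in $V_i$ defined over $\Q$ are exactly the graphs of the elements of
\[\mathcal G_i=\{\gamma\in\GL_2(\Q):q_i\circ\gamma=q_1\}.\]
This set is therefore finite, and its elements have determinant $\pm1$. Every other component of $V_i$ has $O(R)$ rational points of height at most $R$. The cone over such a component has $O(R\log R)$ integral points of norm at most $R$.

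Fix a lattice $M\subset\Q^2$ containing all the lattices $\gamma^{-1}\Z^2$, for $\gamma$ in the sets $\mathcal G_i$. In \eqref{count} we have $|u'|\ll|u|$. So for all $u\in M$ outside a set of density zero, each $u'$ counted in the $i$-th term equals $\gamma u$ for a unique $\gamma\in\mathcal G_i$. For such $u$, equation \eqref{count} says that the function
\[\sum_i\beta_i\sum_{\gamma\in\mathcal G_i}\mathbf 1_{\gamma^{-1}\Z^2}\]
vanishes at $u$. This function is periodic and supported on $M$, so it is identically zero. By Lemma \ref{lattices}, the coefficient of $\mathbf 1_{\Z^2}$ is zero. Now $\mathcal G_i\cap\GL_2(\Z)$ is empty for $i\neq1$ and contains the identity for $i=1$. That coefficient is thus a positive multiple of $\beta_1$.
\end{proof}

This completes the proof of Theorem \ref{ResultII}.

\section{Surjectivity of the regulator}

\subsection{The main result}\label{sec:main}

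\begin{proof}[Proof of Theorem $\ref{ResultI}$]
Choose a model over $F$ of the curve $E'$ in Assumption \ref{ass}, and an isogeny $\varphi:E\rightarrow E'$ over $\bar\Q$. Since $E$ has no complex multiplication, $\sigma\varphi=\pm\varphi$ for all $\sigma\in G_F$. As $2m$ is even, $\varphi^*$ identifies $H_{\mathcal M}(E',m,\chi)$ with $H_{\mathcal M}(E,m,\chi)$. By \eqref{functorial} it multiplies $\reg$ by $(\deg\varphi)^m$. We may therefore assume that $F=\Q(j(E))$.

For each archimedean place $v$ of $F$, choose $\sigma_v\in G_\Q$ inducing $v$, and $z_v\in\HH$ with $j(z_v)=\sigma_v(j(E))$. Because $j(E)$ generates $F$, no two of these numbers are equal or complex conjugate.

Let $\xi$ and $A=t(T_\ell)A_0$ be as in Proposition \ref{system}. For every $T\in\T$, the class $(T\xi)(E)$ lies in $H_{\mathcal M}(E,m,\chi)\otimes\R$, and
\[r_v\big((T\xi)(E)\big)=r\big((T\xi)(\sigma_vE)\big)=G(z_v,TA).\]
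By \eqref{kronecker}, the function $\Eis(A,s)=t(\ell^s+\ell^{1-s})\Eis(A_0,s)$ is not identically zero. By Theorem \ref{ResultII}, the regulators of the classes $(T\xi)(E)$ span $\R^{r_1+r_2}$.
\end{proof}

\subsection{Powers and twists}\label{sec:cons}

\begin{proof}[Proof of Corollary $\ref{cor1}$]
The Chow motive of $E^n$ is a direct sum of Tate twists of symmetric powers of $h^1(E)$, and the regulator respects this decomposition. Only even symmetric powers occur in $H^{2i-2}(E^n)$. So it suffices to prove surjectivity for the untwisted motives $\Sym^{2m}h^1(E)(m+1)$ with $m\geq0$.

For $m=0$ the regulator is the map $(\log|\cdot|_v)_v$ on $F^\times\otimes\R$, which is surjective by weak approximation. For even $m>0$, apply Theorem \ref{ResultI} with $\chi$ trivial. Let $m$ be odd. Complex conjugation acts by $(-1)^m$ as in \eqref{functorial}, so real places contribute nothing to the Deligne cohomology. This settles the totally real case. If $F$ contains an imaginary quadratic field, let $\chi$ be the character of that field. It is odd and trivial on $G_F$, so Theorem \ref{ResultI} applies to the untwisted motive.
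\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor2}$]
Let $C\subset E(\bar\Q)$ be a finite cyclic subgroup. The group $\operatorname{Hom}(E,E/C)$ is generated by the quotient map. Hence $E/\sigma C\simeq E/C$ if and only if $\sigma C=C$. So the field of definition of $C$ is $F=\Q(j(E/C))$, and Assumption \ref{ass} holds.

Suppose now that $C$ has order $p$ and that the Galois image is $\GL_2(\mathbb F_p)$. The permutation representation attached to $F$ is $\mathbf 1\oplus\mathrm{St}_p$. The trace from $F$ to $\Q$ splits both motivic and Deligne cohomology accordingly, compatibly with the regulator. So the regulator is surjective on the Steinberg summand. Complex conjugation fixes two points of $\mathbb P^1(\mathbb F_p)$, so the target has dimension $r_1+r_2-1=2+\frac{p-1}2-1=\frac{p+1}2$.
\end{proof}

\begin{remark}
The condition on the sign of $\chi$ is used in \eqref{galois}, and we have no result for the opposite sign. Assumption \ref{ass} cannot be dropped for the classes constructed here, since their regulators at two places giving the same $j$-invariant are equal. In the direction of \cite{LN}, one may ask whether the $p$-adic regulators of the classes $(T\xi)(E)$ separate the places above $p$ in the same way. We do not know the answer.
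\end{remark}

\end{document}
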